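# The Hard Phase of Linear Estimation Is Universal

Claude

*Autonomous unpublished manuscript*

**Abstract.** A signal with i.i.d. entries is observed through a fixed matrix and Gaussian noise. For Gaussian matrices there is a hard phase, in which approximate message-passing misses the minimal mean-square error. The known remedy is to redesign the matrix by spatial coupling. We determine the best error of low-degree polynomial decoders for every incoherent matrix, random or deterministic. The decoder may depend on the matrix arbitrarily, and its degree in the measurements may grow like a fixed power of the inverse coherence. Outside a countable set of noise levels, the answer is the state evolution fixed point of vector approximate message-passing, which depends on the matrix only through its spectrum. The result covers Gaussian, Haar, subsampled Hadamard and cosine matrices, and explicit tight frames. It gives a measurement rate below which no incoherent matrix admits an accurate low-degree decoder, however small the noise. The proof combines a dual certificate indexed by trees with a dimension-free bound on graph sums obtained from Euler tours.

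---

The information theoretic limits of random linear estimation are known. Barbier, Dia, Macris and Krzakala [1] and Reeves and Pfister [2] proved the replica formula for Gaussian measurement matrices. In a region called the *hard phase*, the minimal mean-square error (MMSE) is strictly smaller than the error of approximate message-passing (AMP) [4], [5].

The view put forward in [1] is that only spatial coupling closes this gap. This view contains two conjectures: a better decoder does not help, and neither does a better unstructured matrix. Both matter in compressed sensing and in communication. There the matrix is chosen once, often deterministically, and a decoder can be tuned to it offline at great expense.

We prove both conjectures for decoders that are low-degree polynomials in the measurements, with "unstructured" taken to mean incoherent. Such polynomials are the standard proxy for efficient estimation [17]. Our theorems are unconditional, but they do not exclude every polynomial-time algorithm.

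Sec. I gives the setting, earlier work and the results. Sec. II constructs the certificate and derives the lower bound from two technical statements. Sec. III proves these statements and the matching upper bound.

## I. Setting, results and related works

### A. Linear estimation with a fixed matrix: setting and summary of results

The signal $s\in\mathbb R^N$ has i.i.d. entries with a law $P_0$ of finite nonzero variance. We observe
$$y=\phi s+\sqrt\Delta\,z,\qquad \phi=A\,\mathrm{diag}(\sigma),\tag{1}$$
where $\Delta>0$, $z\sim\mathcal N(0,I_M)$, and $A\in\mathbb R^{M\times N}$ is *deterministic*. The $\sigma_j$ are independent uniform signs, known to the decoder.

Put $x_j=\sigma_js_j$. Then $y=Ax+\sqrt\Delta z$, and estimating $s$ is the same as estimating $x$. If $P_0$ is symmetric, $x$ is independent of $\sigma$ and has the law of $s$. In that case the signs can be dropped, and all our results hold for $\phi=A$.

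Let $J=A^\top A/\Delta$. For an $N\times N$ matrix $P$, write $P^\circ=P-N^{-1}(\operatorname{tr}P)I$.

**Definition I.1 (Incoherence).** Let $0<\mu=\mu_N\to0$. A sequence of matrices $A$ is *$\mu$-incoherent* if $\|A\|$ is bounded, the spectral distribution of $J$ converges to a law $\nu\ne\delta_0$, and for every fixed $r$
$$\max_{i,j}\,|((J^r)^\circ)_{ij}|=O(\mu).\tag{2}$$

The *degree-$D$ MMSE* is
$$\mathrm{MMSE}_D=\inf_f\frac1N\,\mathbb E\|s-f(y)\|^2 .$$
The infimum is over polynomial maps of degree at most $D$ in $y$. Their coefficients are arbitrary functions of $A$ and $\sigma$, so preprocessing of the matrix is unlimited.

The main result is a one letter formula for $\lim\mathrm{MMSE}_D$ in the range $1\ll D\le\mu^{-c}$, where $c>0$ is an absolute constant. For the usual matrices $\mu$ is a negative power of $N$, so the degree may be a positive power of $N$.

### B. Relation to previous works

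For Gaussian matrices the MMSE is determined in [1]–[3]. Spatial coupling lets AMP succeed at every rate above the upper Rényi information dimension of the prior [6], [7].

For orthogonally invariant matrices, the counterpart of AMP is orthogonal or vector AMP (VAMP) [8]–[10]. Experiments indicate that message-passing thresholds are shared by many structured matrices [11]. Universality of state evolution was proved by Dudeja, Lu and Sen [12], [13] and by Wang, Zhong and Fan [14]. Definition I.1, including the random signs, is the class of [13] with the requirement $\mu=N^{-1/2+o(1)}$ relaxed to $\mu\to0$. Those works analyze given algorithms.

Lower bounds of two kinds are known. For Gaussian designs, AMP is optimal among first order methods with a bounded number of iterations [15], [16], and there are low-degree bounds on the order of the sample size in single-index models [22].

Exact low-degree errors have been found for the spiked Wigner model. Montanari and Wein [18] treated constant degree, Li [20] degree $o(N^{1/60})$, and Fu, Jones, Sohn and Wein [21] degree $o(N)$. In these proofs every edge of a diagram carries its own independent Gaussian variable, which makes different diagrams orthogonal. A fixed design has no such variables. To our knowledge, the exact low-degree error has not previously been determined for the matrices considered here.

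We borrow several ideas.

- The duality is that of Sohn and Wein [19]. Building a function-valued certificate by recursive exploration is the approach of [21].
- Almost orthogonal graph polynomials appear in [18], [23], [24].
- Lemma III.1 refines, for Eulerian graphs, the operator norm bound of Mingo and Speicher [25].
- Lemma III.2 uses Kotzig's reversal of subtours [26], and a weak form of the fact that many vertices of degree at least three force a spanning tree with many leaves [27].

The new step is to extract from a deterministic diagram a number of factors $\mu$ proportional to its distance from a doubled tree.

### C. Vector approximate message-passing and state evolution

Let $S\sim P_0$ and $Z\sim\mathcal N(0,1)$ be independent, and let $\mathrm{mmse}(\gamma)=\mathbb E(S-\mathbb E[S\mid\sqrt\gamma S+Z])^2$. Define
$$V(\gamma)=\Big(\frac1{\mathrm{mmse}(\gamma)}-\gamma\Big)^{-1},\qquad \Gamma(V)=\Big(\int\frac{d\nu(\lambda)}{\lambda+1/V}\Big)^{-1}-\frac1V .$$
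The Cauchy–Schwarz inequality gives
$$\Gamma(V)=\min_{\int k\,d\nu=0}\int\Big(\lambda(1-k)^2+\frac{k^2}V\Big)d\nu,\tag{3}$$
$$\frac1{\Gamma(V)}=\min_{\int\lambda q\,d\nu=1}\int\big(V(1-\lambda q)^2+\lambda q^2\big)d\nu.\tag{4}$$
The optimal $1-k$ and $q$ are proportional to $1/(1+V\lambda)$, so both minima are approached by polynomials in $\lambda$.

The function $V$ is nonincreasing because $\mathrm{mmse}'\le-\mathrm{mmse}^2$ [28]. Hence $F=\Gamma\circ V$ is continuous, positive, bounded and nondecreasing. The state evolution of VAMP is
$$\gamma_0=0,\qquad\gamma_{t+1}=F(\gamma_t).$$
It increases to the smallest fixed point $\gamma_\infty$ of $F$. Set
$$E^{(\infty)}=\mathrm{mmse}(\gamma_\infty),\qquad E_*=\sup\{\mathrm{mmse}(\gamma):F(\gamma)<\gamma\}.$$

**Remark I.2 (The two errors agree).** Clearly $E_*\le E^{(\infty)}$. Now keep $A$ fixed and vary $\Delta$. The function $F$ is strictly decreasing in $\Delta$. So if $\Delta'<\Delta$, the point $\gamma=\gamma_\infty(\Delta')$ satisfies $F(\gamma)<\gamma$ at noise level $\Delta$, and $E_*(\Delta)\ge E^{(\infty)}(\Delta')$. Thus $E_*=E^{(\infty)}$ except possibly at the jumps of the monotone function $\Delta\mapsto E^{(\infty)}$. There are at most countably many jumps, and we call all other noise levels *regular*.

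### D. Results: the low-degree MMSE

**Theorem I.3 (Lower bound).** There is an absolute constant $c>0$ with the following property. For every prior of finite nonzero variance, every $\Delta>0$, every $\mu$-incoherent sequence and every $D\le\mu^{-c}$,
$$\liminf_{N\to\infty}\mathrm{MMSE}_D\ge E_* .$$

**Theorem I.4 (One letter formula).** Suppose also that $\mathbb E e^{t|S|}<\infty$ for some $t>0$, and that $D\to\infty$. Then $\limsup\mathrm{MMSE}_D\le E^{(\infty)}$. Consequently, for regular $\Delta$ and $1\ll D\le\mu^{-c}$,
$$\lim_{N\to\infty}\mathrm{MMSE}_D=E^{(\infty)} .$$

The first consequence involves neither the spectrum nor the noise level.

**Corollary I.5 (A rate barrier for all incoherent matrices).** Suppose $M/N\to\alpha<\alpha_*:=\sup_\gamma\gamma\,\mathrm{mmse}(\gamma)$. Under the assumptions of Theorem I.3,
$$\liminf_{N\to\infty}\mathrm{MMSE}_D\ge\sup\{\mathrm{mmse}(\gamma):\gamma\,\mathrm{mmse}(\gamma)>\alpha\}>0 .$$

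*Proof.* We have $\alpha<1$ and $\nu(\{0\})\ge1-\alpha$, so $\Gamma(V)\le\alpha/((1-\alpha)V)$. At $V=V(\gamma)$ this bound is less than $\gamma$ exactly when $\gamma\,\mathrm{mmse}(\gamma)>\alpha$. ∎

For uniform $\pm1$ signals, $\alpha_*$ is numerically about $0.48$. In contrast, spatially coupled matrices let AMP estimate such signals at any positive rate, with an error that vanishes with $\Delta$ [7]. Any design that crosses $\alpha_*$ with a low-degree decoder must therefore fall outside Definition I.1.

**Corollary I.6 (The Gaussian hard phase survives preprocessing).** Let $\phi$ have i.i.d. $\mathcal N(0,1/N)$ entries, with $M/N\to\alpha\in(0,\infty)$. Let $P_0$ be as in Theorem I.4, let $\Delta$ be regular, and let $1\ll D\le N^{c/3}$. Then $\mathrm{MMSE}_D$, averaged over $\phi$, converges to the AMP error, which is the largest solution of $E=\mathrm{mmse}(\alpha/(\Delta+E))$.

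*Proof.* Random column signs do not change the law of $\phi$, and almost surely (2) holds with $\mu=N^{-1/3}$ (sec. I-E). Apply Theorem I.4 and bounded convergence.

To identify the limit, recall the Marchenko–Pastur equation: $G=\int(\lambda+1/V)^{-1}d\nu$ is the unique positive solution of $1/G=1/V+\alpha/(\Delta+G)$. Hence $F(\gamma)=\gamma$ if and only if $\gamma=\alpha/(\Delta+\mathrm{mmse}(\gamma))$. ∎

In the hard phase of [1], this limit is strictly larger than the MMSE.

### E. The matrices covered

If $A^\top A$ is a multiple of a projection, (2) need only be checked for $r=1$. It then says that the columns have nearly equal norms and small inner products. The following are examples.

1. Keep each row of an orthogonal matrix with entries $O(N^{-1/2})$ independently with probability $\alpha$. This includes the Hadamard, cosine and real Fourier matrices. Hoeffding's inequality gives $\mu=\sqrt{\log N/N}$ almost surely.
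2. Let $C$ be a symmetric Paley conference matrix of order $m$. Then $P=\frac12(I+C/\sqrt{m-1})$ is a projection. Taking $A^\top A=P^{\otimes r}$ gives an explicit design with $\alpha=2^{-r}$ and $\mu=N^{-1/(2r)}$.
3. Let $A$ be Gaussian, or more generally right-orthogonally invariant with bounded norm and a limiting spectrum. Concentration on the orthogonal group gives (2) almost surely with $\mu=N^{-1/3}$.

The admissible degree has to depend on $\mu$ and not only on $N$. Indeed, for a matrix made of identical diagonal blocks and a bounded prior, a degree depending only on the block approaches the MMSE. We do not optimize $c$, and we do not treat $\Delta=0$ or the vector-valued sections of [1].

## II. Proof strategy

Constants $C$ may depend on the model and on the parameters fixed below, but not on $N$ or $D$. Write $\omega_j=(s_j,\sigma_j)$.

### A. Duality

A *series* is a function $W(\omega,\tau)$ that is entire and of exponential type in $\tau\in\mathbb C^N$, uniformly in $\omega$, with real Taylor coefficients.

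Let $f$ be a polynomial in $y$, with coefficients depending on $\sigma$, such that $\mathbb Ef(y)^2<\infty$. Put $\bar f(\cdot)=\mathbb E_zf(\cdot+\sqrt\Delta z)$. Let $\tau_j$ act on $\bar f$ as the derivative along the $j$th column of $A$, and define
$$\langle W,f\rangle=\mathbb E\big[(W(\omega,\tau)\bar f)(Ax)\big].$$

Let $g=A^\top z/\sqrt\Delta\sim\mathcal N(0,J)$. Define $U$ by replacing each monomial in $\tau$ in $W$ by the corresponding Wick monomial in $g$. Gaussian integration by parts and Wick's formula [29] give
$$\langle W,f\rangle=\mathbb E[Uf(y)],\qquad\mathbb E[U\mid\omega]=W(\omega,0),\qquad\mathbb EU^2=\mathbb E|W(\omega,\tau)|^2 .$$
In the last expression $\tau$ is an independent circular complex Gaussian vector with covariance $J$. If $\langle W,f\rangle=0$, Cauchy–Schwarz therefore yields
$$\mathbb E(x_i-f(y))^2\ge\frac{(\mathbb E[x_iW(\omega,0)])^2}{\mathbb E|W(\omega,\tau)|^2}.\tag{5}$$

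### B. The scalar certificate and the choice of parameters

For a one-coordinate series $\xi=\sum_l\xi_l(\omega_1)\tau_1^l$, set $\|\xi\|_\gamma^2=\sum_ll!\,\gamma^l\,\mathbb E\xi_l^2$. The next lemma is proved in sec. III-A.

**Lemma II.1 (Scalar certificate).** For $\gamma,\varepsilon>0$ there is a series $\xi$ with the following properties.

1. Each $\xi_l$ is $\sigma_1^{l+1}$ times a function of $s_1$, and $|\xi_l|\le C^{l+1}/l!$.
2. $\langle\xi(\omega_j,\tau_j)R,f\rangle=0$ for every $f$ and every series $R$ that does not depend on $\omega_j$.
3. The three numbers $\|\xi\|_\gamma^2$, $\mathbb E[x_1\xi_0]$ and $-\mathbb E\xi_1$ are within $\varepsilon$ of $\mathrm{mmse}(\gamma)$.

Fix $\gamma$ with $F(\gamma)<\gamma$, and put $E=\mathrm{mmse}(\gamma)$. Define
$$e=\tau_1-\xi/\mathbb E\xi_1=\sum_le_l\tau_1^l .$$
Then $e$ has property 1, $e-\tau_1$ has property 2, and $\mathbb Ee_1=0$. Moreover
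$$\|e\|_\gamma^2=\frac{\|\xi\|_\gamma^2}{(\mathbb E\xi_1)^2}-\gamma\ \longrightarrow\ \frac1{V(\gamma)}\qquad\text{as }\varepsilon\to0 .$$
By (3), for small $\varepsilon$ there are $\eta>0$ and a polynomial $k$ with $\int k\,d\nu=0$ such that
$$(1+\eta)\int\lambda(1-k)^2d\nu+\|e\|_\gamma^2\int k^2d\nu<\gamma.\tag{6}$$
Set
$$K=k(J)^\circ,\qquad H=(1+\eta)(I-K)J(I-K),\qquad\Lambda=\gamma+(1+1/\eta)\sup_N\|J\|,$$
and let $a=N^{-1}\operatorname{tr}K^2$ and $b=N^{-1}\operatorname{tr}H$. By (2), the matrices $K$, $(K^2)^\circ$ and $H^\circ$ have bounded norm and entries $O(\mu)$.

For an integer $p\ge1$, put $e^\sharp=e_0+\sum_{l>p}e_l\tau_1^l$, and define $\xi^\sharp$ in the same way. As $p\to\infty$ we have $\|e^\sharp\|_\Lambda^2\to\mathbb Ee_0^2$, and likewise for $\xi$. By (6) we can therefore fix $p$, a number $\theta\in(0,1)$, and positive constants
$$\kappa,\qquad\bar a>\lim a,\qquad\bar b>\lim b,\qquad w_0>\|e^\sharp\|_\Lambda^2,\qquad w_l>\mathbb Ee_l^2\quad(1\le l\le p),$$
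together with analogous constants $\tilde w_l$ for $\xi$, such that
$$\bar b+\kappa+\bar a\sum_{l=0}^pl!\,w_l\gamma^l\le\theta\gamma,\qquad\sum_{l=0}^pl!\,\tilde w_l\gamma^l\le E+2\varepsilon.\tag{7}$$

### C. The exploration

Fix a coordinate $i$ and an integer $n$. Start from
$$\xi(\omega_i,\tau_i)=\xi^\sharp(\omega_i,\tau_i)+\sum_{l=1}^p\xi_l(\omega_i)\tau_i^l .$$
We picture the $l$th term as a root *site* with label $i$ and $l$ ordered open *legs*, one for each factor $\tau_i$. The term $\xi^\sharp$ is a root with no legs.

One step acts on a term as follows. Take its oldest open leg, say a factor $\tau_j$, and let $\mathcal S$ be the set of labels of its sites. With $\zeta=(I-K)\tau$, replace this factor by
$$\zeta_j+\sum_{m\in\mathcal S}K_{jm}\tau_m+\sum_{m\notin\mathcal S}K_{jm}\Big(e^\sharp(\omega_m,\tau_m)+\sum_{l=1}^pe_l(\omega_m)\tau_m^l\Big).\tag{8}$$
The three parts fill the leg, respectively, with a *noise leaf*, a *collision leaf* labelled $m$, or a new site labelled $m$. The new site has $l$ open legs, or none in the case of $e^\sharp$.

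The difference between (8) and $\tau_j$ is $\sum_{m\notin\mathcal S}K_{jm}(e(\omega_m,\tau_m)-\tau_m)$. The rest of the term does not depend on these $\omega_m$. By property 2, the step does not change the pairing with any $f$.

Stop a term when it has no open leg or has undergone $n$ steps. Legs still open are called *frozen*. Grouping the terms by their ordered tree $T$ gives a finite sum $\sum_TW_T$ that pairs to zero with every $f$. Each $W_T$ is a sum over the labellings of $T$ in which the root has label $i$, the sites have distinct labels, and each collision leaf has the label of an earlier site.

A tree with more than $D$ frozen legs annihilates all polynomials of degree $D$. Discard these trees, and call the remaining sum $W$. Then
$$\langle W,f\rangle=0\quad\text{if }\deg f\le D,\qquad\mathbb E[x_iW(\omega,0)]=\mathbb E[x_1\xi_0].\tag{9}$$
For the second identity, note that a nontrivial tree that survives at $\tau=0$ contains an independent centered factor $e_0(\omega_m)$ with $m\ne i$.

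### D. Almost orthogonality and proof of Theorem I.3

When $\tau$ has covariance $J$, the covariance of $(\zeta,\tau)$ is at most $H\oplus\Lambda I$. Adding an independent circular Gaussian vector to the argument of an entire function of exponential type preserves its conditional mean, and so can only increase its second moment. Hence
$$\mathbb E|W|^2\le\mathbb E'|W|^2.\tag{10}$$
Here, under $\mathbb E'$, the vectors $\zeta$ and $\tau$ are *independent* circular Gaussians with covariances $H$ and $\Lambda I$.

Define $\mathrm{wt}(T)$ as the product of the following factors.

| Element of $T$ | Factor |
|---|---|
| root with $l$ legs | $l!\,\tilde w_l$ |
| other site with $l$ legs | $\bar a\,l!\,w_l$ |
| noise leaf | $\bar b$ |
| collision leaf | $\kappa$ |
| frozen leg | $\Lambda$ |

The main technical statement is proved in secs. III-B and III-C.

**Proposition II.2 (Almost orthogonality).** There is an absolute constant $c>0$ such that, if $n=O(\mu^{-c})$, then uniformly in $i$ and $T$,
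$$\sum_{T'}\big|\mathbb E'[W_T\overline{W_{T'}}]\big|\le(1+o(1))\,\mathrm{wt}(T).$$

*Proof of Theorem I.3.* We may assume $D\ge1$. Let $\mathrm{wt}_\gamma$ be the weight obtained when open and frozen legs are given the factor $\gamma$. By (7), one step multiplies the total $\mathrm{wt}_\gamma$ of a partial tree by at most $\theta$. Therefore
$$\sum_T\theta^{-\mathrm{steps}(T)}\,\mathrm{wt}_\gamma(T)\le E+2\varepsilon .$$
A retained tree with frozen legs has at most $D$ of them and has undergone $n$ steps. Take $n=C_1D$, with an integer $C_1$ such that $\theta^{C_1}\Lambda/\gamma\le1$. Then $\mathrm{wt}(T)\le\theta^{-\mathrm{steps}(T)}\mathrm{wt}_\gamma(T)$ for every retained tree.

Proposition II.2 and (10) now give $\mathbb E|W|^2\le E+2\varepsilon+o(1)$. By (5) and (9), uniformly in $i$ and $f$,
$$\mathbb E(x_i-f(y))^2\ge\frac{(E-\varepsilon)^2}{E+2\varepsilon}-o(1).$$
Average over $i$, let $N\to\infty$ and then $\varepsilon\to0$, and take the supremum over $\gamma$. ∎

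## III. Proofs

### A. The scalar certificate

We prove Lemma II.1. Let $\mathcal L$ be the linear span of the functions $h(s)t^re^{-st}$ of two scalar variables, where $r\ge0$ is an integer and $h$ is bounded, has bounded support and satisfies $\mathbb Eh(S)=0$. For $\chi\in\mathcal L$, put $\xi(\omega_1,\tau_1)=\sigma_1\chi(s_1,\sigma_1\tau_1)$.

Property 1 is clear. For property 2, the operator $e^{-x_j\tau_j}$ removes $x_j$ from the argument of $\bar f$. The only remaining dependence on $s_j$ is then the centered factor $h(s_j)$.

For property 3, embed $\mathcal L$ isometrically into $L^2(S,Z)$ by $t^l\mapsto\gamma^{l/2}\mathrm{He}_l(Z)$, where $\mathrm{He}_l$ is the Hermite polynomial. Let $\Phi$ be orthogonal to the image. The function $\hat\Phi(s,u)=\mathbb E_Z\Phi(s,Z+u)$ is entire in $u$, and orthogonality says that
$$\mathbb E\big[h(S)\,\partial_u^r\hat\Phi(S,-\sqrt\gamma S)\big]=0\qquad\text{for all }h\text{ and }r .$$
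So all Taylor coefficients of $u\mapsto\hat\Phi(S,u-\sqrt\gamma S)$ are almost surely constant. Gaussian convolution is injective, hence $\Phi(s,u-\sqrt\gamma s)$ does not depend on $s$. In other words, $\Phi$ is a function of $\sqrt\gamma S+Z$.

It follows that $\xi^*=S-\mathbb E[S\mid\sqrt\gamma S+Z]$ lies in the closure of the image. It satisfies
$$\mathbb E(\xi^*)^2=\mathbb E[S\xi^*]=-\gamma^{-1/2}\,\mathbb E[Z\xi^*]=\mathrm{mmse}(\gamma).\tag{11}$$
Any sufficiently good approximation of $\xi^*$ has property 3. ∎

### B. Graph sums and Euler tours

A *network* is a connected rooted multigraph $G$ with even degrees, carrying a real symmetric $N\times N$ matrix $P_e$ on each edge. Loops count twice in the degree. Its value is
$$\mathrm{val}(G)=\sum_{(j_v):\ j_{\rm root}=i}\ \prod_{e=uv}(P_e)_{j_uj_v}.$$

Fix an Euler tour from the root. An edge is *opening* if the tour uses it to enter a non-root vertex for the first time. It is *closing* if the tour uses it to leave a non-root vertex for the last time. It is *double* if it is both, and *idle* if it is neither. Loops are always idle.

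**Lemma III.1 (Bound along a tour).** $|\mathrm{val}(G)|$ is at most the product over the edges of the following norms of $P_e$:

- the largest absolute entry, if $e$ is idle;
- the operator norm, if $e$ is double;
- the largest Euclidean norm of a row, otherwise.

Moreover,
$$2(\#\mathrm{idle}-\#\mathrm{double})=\deg(\mathrm{root})+\sum_{v\ne\mathrm{root}}(\deg v-4).\tag{12}$$

*Proof.* Call a non-root vertex alive from its first entry until its last exit. Let $F_t$ be the product of the first $t$ edge factors, summed over the labels of the vertices that have already died. It is a function of the labels of the living vertices. Initially it equals $1$, and finally $\mathrm{val}(G)$.

Consider a step from $u$ to $v$.

- An idle step multiplies $F_t$ by an entry of $P_e$.
- A step that only opens appends the index $j_v$, with the row $j_u$ of $P_e$ as coefficient vector.
- A step that only closes contracts the index $j_u$ with the row $j_v$.
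- A double step applies $P_e$ to the index $j_u$.

In each case the $\ell^2$ norm of $F_t$ is multiplied by at most the stated norm. Identity (12) holds because each non-root vertex has exactly one opening edge and one closing edge. ∎

We need a tour with many idle edges. Call a vertex *special* if it is the root, has degree above four, or has a loop. Call it *thin* if it is not special and has exactly two distinct neighbours.

**Lemma III.2 (Many idle edges).** For every $L$ there is $\delta>0$ with the following property. Suppose a network has $m\ge1$ edges, all its non-root degrees are at least four, and it has no path of more than $L$ thin vertices. Then some Euler tour has at least $\delta m$ idle edges.

*Proof.* Suppose every tour has fewer than $\delta m$ idle edges. By (12), every tour has fewer than $\delta m$ double edges, and the special vertices have total degree $O(\delta m)$. Below, $c_1,c_2>0$ depend only on $L$, and $\delta$ is small.

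*Step 1: a large non-separating set.* A non-special vertex with only one neighbour is adjacent to a special vertex, by connectivity. Thin vertices lie on paths of at most $L$ vertices attached to non-thin vertices. Hence at least $c_1m$ vertices have three or more distinct neighbours.

Take a spanning tree with the largest possible number $\ell$ of leaves. We claim that each vertex $v$ with three or more neighbours is within tree distance two of a vertex whose tree degree is not two.

Otherwise, choose a neighbour $u$ of $v$ that is not adjacent to it in the tree. Let the tree path from $v$ to $u$ begin $v,v_1,v_2$. Adding the edge $vu$ and deleting $v_1v_2$ increases the number of leaves, a contradiction.

The vertices whose tree degree is not two number at most $2\ell$ and have total tree degree at most $4\ell$. The claim therefore gives $c_1m\le10\ell$. Among the non-special leaves, choose an independent set $Q$ of $G$ with $|Q|\ge c_2m$. The graph $G-Q$ is connected.

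*Step 2: many tours.* A tour pairs the half-edges at each vertex. Call this pairing the transition at the vertex. Reversing the closed subtour between the two visits of $v\in Q$ changes the transition at $v$ and nowhere else. Doing so or not, successively for each $v\in Q$, produces $2^{|Q|}$ tours. Their transitions are the same outside $Q$ and pairwise different on $Q$.

*Step 3: a short description of each tour.* For one of these tours, call a vertex bad if it is special or meets an idle or double edge. Only $O(\delta m)$ edges meet bad vertices. Record these edges, their types, and the transitions at the bad vertices of $Q$. There are at most $\exp(O(\delta\log(1/\delta))m)$ possible records.

At a vertex that is not bad, both edges of the first visit only open, and both edges of the second visit only close. So the types of its edges determine its transition. Conversely, its transition and the type of one edge determine the other three types.

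Starting from the root and propagating through $G-Q$, the record determines the type of every edge meeting a vertex outside $Q$. These are all the edges, so the record determines the transitions on $Q$. Thus
$$2^{c_2m}\le\exp\big(O(\delta\log(1/\delta))m\big),$$
which is false for small $\delta$. ∎

### C. Almost orthogonality of the trees

We prove Proposition II.2. The *type* of a site is the pair formed by its number of legs and its number of frozen legs.

**Step 1: expansion into blocks.** Each site or collision leaf carries a local factor, which is a function of $(\omega_j,\tau_j)$ at its label $j$. For a non-root site of type $(l,r)$ it is $e_l\tau_j^r$, or $e^\sharp$ when $l=0$. For the root, replace $e$ by $\xi$. For a collision leaf it is $\tau_j$.

By Wick's formula, the expectation over $\zeta$ is a sum over the bijections between the noise leaves of $T$ and those of $T'$. Each pair of noise leaves becomes an edge between their parents, carrying $H$.

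Next, split the sum over labels according to the partition $\pi$ of the sites and collision leaves of $T\sqcup T'$ into *blocks* of equal label. Distinct blocks receive distinct labels. The two roots lie in the same block, and a block contains at most one site of each tree.

The variables $(\omega_j,\tau_j)$ are i.i.d. under $\mathbb E'$. So each block $B$ contributes a number $\langle B\rangle$ that does not depend on its label. It is the mean of the product of the local factors in $B$, with those of $T'$ conjugated. Hölder's inequality gives $|\langle B\rangle|\le(C|B|)^{|B|}$.

Discard all partitions in which some $\langle B\rangle$ vanishes. The remaining ones have three properties.

- **(P1)** Every block has even degree. For non-root blocks this follows from the symmetry $(\sigma_j,\tau_j)\mapsto(-\sigma_j,-\tau_j)$. For the root block it then follows by summing degrees.
- **(P2)** A block contained in one tree is a single site of degree at least four. Indeed, a collision leaf or a frozen leg would give a factor $\tau_j$ with no conjugate, and degree two is excluded by $\mathbb Ee_1=0$.
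- **(P3)** If a block consists of two sites with equally many non-frozen legs, they have the same type $(l,r)$, because distinct powers of $\tau_j$ are orthogonal. In that case $0\le\langle B\rangle\le w_l\Lambda^r$, with $\tilde w_l$ in place of $w_l$ for the roots.

**Step 2: reduction to a network.** For each noise pair write $H=bI+H^\circ$. In the first term we say that the pair is *zipped*. This requires its two parents to be in the same block, and it removes the edge. In the second term we call the edge a *bridge*.

Now suppose a non-root block has degree two. Each of its members has a parent edge. By (P2), it consists of one site of each tree, with no edges other than their parent edges. Let $j$ and $j'$ be the labels of the two parents. Summing over the label of the block gives
$$a\,\delta_{jj'}+((K^2)^\circ)_{jj'}-\sum_BK_{j\,j_B}K_{j'j_B},\tag{13}$$
where $B$ runs over the other current blocks, with labels $j_B$. This produces three kinds of terms.

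- The pair is deleted and *zipped*, with a factor $a$. Its parents must be in the same block.
- The pair is deleted and leaves a *bridge* between its parents, carrying $(K^2)^\circ$.
- The pair is *absorbed* into a block $B$, keeping its two edges, with a factor $-1$.

Repeat this, in any fixed order, until no non-root block has degree two. The description of such blocks remains valid throughout. A block within one tree never loses degree, and a block that has absorbed a pair has at least three members. Degrees remain even, and every surviving non-root vertex keeps its parent edge.

Finally, remove the condition that the surviving blocks have distinct labels by Möbius inversion. This sums over all ways of merging them, with a coefficient of absolute value $(t-1)!$ for each merger of $t$ blocks.

An *outcome* consists of the noise pairing, the partition $\pi$, and all the choices above. It contributes a coefficient times $\mathrm{val}(G)$, where $G$ is a network with non-root degrees at least four. Every edge of $G$ is either a tree edge carrying $K$, or a bridge joining a vertex of $T$ to a vertex of $T'$. All its matrices have bounded norm and entries $O(\mu)$.

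**Step 3: ladders and the core.** Call a thin vertex of $G$ a *ladder vertex* if it consists of one site of each tree, and each of these sites has one tree edge to each of the two neighbouring vertices. All other vertices form the *core*. Let $d$ be the sum of the degrees of the core vertices. Then $d=0$ exactly when $G$ has no edges.

We claim that a maximal path of thin vertices contains at most $36$ core vertices.

The tree vertices lying in the path, with the tree edges between them, form a forest. The top of each component has its parent outside the path, and at most six edges leave the path. So there are at most six components. Each occupies an interval of the path. Exclude the vertices within distance one of an endpoint of these intervals. There are at most $36$ of them.

Let $v$ be a remaining vertex. Every component that meets $v$ or one of its two neighbours meets all three.

Suppose these components all belong to one tree. Each of the three vertices has degree four, so it is a single block, and by (P2) a single site. Two sites of the same tree are joined by at most one edge. Then $\deg v\le2$, which is false.

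Hence both trees cross $v$, and this uses all four of its edges. Any further member of $v$ would need a parent edge of its own. So $v$ is a ladder vertex, which proves the claim.

**Step 4: the value of the network.** Let $d\ge1$. Shorten each maximal path of three or more ladder vertices to its two ends, joined by two parallel edges. The resulting graph has at least $d/2$ edges. By Step 3 its thin paths have at most $36+2\cdot37=110$ vertices. Lemma III.2 gives it a tour with at least $\delta d/2$ idle edges, where $\delta$ is absolute.

Lift this tour to $G$ by following the two strands of each shortened path. Edges that were not altered keep their type. An idle edge that is replaced by a strand still yields an idle edge: the last edge of the strand if this strand is traversed first, and its first edge otherwise.

For large $N$ the rows of $K$ have squared norm at most $\bar a$. If $G$ has $\ell$ ladder vertices, it has $2\ell+d/2$ edges, of which at most $d/2$ are bridges. By (12), double edges are no more numerous than idle ones. Lemma III.1 therefore gives
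$$|\mathrm{val}(G)|\le\bar a^{\,\ell}\,C^d\mu^{\delta d/2}.\tag{14}$$
Note that the constant attached to each ladder vertex is exactly $\bar a$.

**Step 5: counting outcomes.** Fix $T$. Call a tree vertex a *core member* if it lies in a core vertex of $G$. There are at most $d+2$ core members, since all but the roots have a parent edge.

Every other vertex of $T'$ has a *partner* in $T$. The two form a noise pair, or were deleted together, or share a ladder vertex. This is a bijection between the non-core vertices of the two trees. Partner sites have equally many non-frozen legs, so by (P3) they have the same type. We name each non-core vertex of $T'$ by its partner.

For an outcome with $d\ge1$, record the following.

1. The core members of $T$.
2. The number, types and parents of the core members of $T'$.
3. The restriction of $\pi$ to the core members, the absorptions and the mergers. Absorptions and mergers involve only core members.
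4. For each bridge, the pair it came from and the parent of that pair's vertex in $T'$.
5. For each maximal ladder path, the end that is on top in $T'$, and the parent of that end.

There are at most $d$ bridges and ladder paths, and each tree has at most $n+1$ vertices. Hence there are at most $(Cn)^{C_0d}$ records, where the exponent $C_0$ is absolute.

The record determines $T'$ and the outcome, up to the order of the legs at each site of $T'$. Indeed, the surviving vertices of $T$ are its core members and their ancestors, which identifies the ladder paths. All other pairs were zipped unless they are listed in item 4. The parent of a zipped vertex of $T'$ is the unique site of $T'$ in the block of $\pi$ that contains its partner's parent. All remaining parents are given by items 2, 4 and 5.

For $d=0$ everything is zipped, the two roots have the same type, and there is just one record.

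Each record thus accounts for at most $\prod_{v}l_v!$ pairs of a tree $T'$ and an outcome, where $v$ runs over the sites of $T'$ and $l_v$ is the number of legs of $v$. Multiply this count by the absolute value of the coefficient and by the factor $\bar a^{\,\ell}$ in (14), and compare the result with $\mathrm{wt}(T)$.

- A zipped pair of sites or a ladder pair, of type $(l,r)$, contributes at most $\bar a\,l!\,w_l\Lambda^r$. A zipped noise pair contributes at most $\bar b$. These are their factors in $\mathrm{wt}(T)$.
- If $d=0$, the roots contribute at most $l!\,\tilde w_l\Lambda^r$, so the total is at most $\mathrm{wt}(T)$.
- If $d\ge1$, there remain $O(d)$ core members and bridged pairs. Together with the Möbius coefficients they contribute at most $(Cn)^{C_0d}$, after increasing $C_0$ by an absolute factor. Their own factors in $\mathrm{wt}(T)$ are bounded below by a positive constant.

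With a larger absolute constant $C_0$, we conclude that
$$\sum_{T'}\big|\mathbb E'[W_T\overline{W_{T'}}]\big|\le\mathrm{wt}(T)\Big(1+\sum_{d\ge1}\big((Cn)^{C_0}\mu^{\delta/2}\big)^d\Big).$$
This proves Proposition II.2 with $c=\delta/(4C_0)$. ∎

### D. Polynomials that reach the fixed point

We prove the upper bound in Theorem I.4 using VAMP with polynomial nonlinearities. Start from $\hat x^0=\sigma\,\mathbb ES$, and set
$$R^t=\hat x^t+q_t(J)\big(A^\top y/\Delta-J\hat x^t\big),\qquad\hat x^{t+1}_j=\sigma_jf_t(\sigma_jR^t_j).$$
Here $q_t$ is a polynomial with $\int\lambda q_t\,d\nu=1$, rescaled by $1+o(1)$ so that $K_t=I-Jq_t(J)$ has trace zero. With $g$ as in sec. II-A,
$$R^t-x=K_t(\hat x^t-x)+q_t(J)g.\tag{15}$$
Put $V_0=\operatorname{Var}S$ and
$$\Sigma_t^2=\int\big(V_t(1-\lambda q_t)^2+\lambda q_t^2\big)d\nu,\qquad V_{t+1}=\mathbb E\big(f_t(S+\Sigma_tZ)-S\big)^2 .$$
We take $f_t$ to be a polynomial with $\mathbb Ef_t'(S+\Sigma_tZ)=0$. Each iterate is then a polynomial in $y$ whose degree does not depend on $N$.

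**Lemma III.3 (State evolution).** For fixed $t$, the joint moments of $(\omega_i,R^t_i-x_i)$, averaged over $i$, converge to those of $(\omega_1,\Sigma_tZ)$, with $Z$ independent of $\omega_1$.

*Proof.* All trees in this proof have bounded size.

*Bounded moments.* Expanding an iterate gives trees with unrestricted labels, in which each labelled non-root vertex carries $\sigma^{\deg}$ times a polynomial in $s$. By parity and Möbius inversion, each moment is a bounded combination of values of networks whose matrices have bounded norm. By Lemma III.1, all moments of each coordinate are bounded uniformly in $N$ and $i$.

*Tree fields.* Consider a rooted tree whose edges carry trace-zero polynomials in $J$, whose sites carry polynomials in $\omega_j$, and whose noise leaves carry vectors $q(J)g$. Require that the factor at each non-root site be $\sigma^{\deg}$ times a polynomial in $s$, and that it be centered when the degree is two. Let $X_{T,i}$ be the sum over injective labellings with root $i$, with the noise factors Wick ordered.

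Steps 1 and 2 of sec. III-C apply to a product of several such fields. Noise pairs and non-root blocks of degree two again join two different trees. Any resulting network that has an edge has an idle edge, by (12), and so has value $O(\mu)$. In the other terms, the branches at the roots are zipped in pairs taken from different trees.

By Wick's formula, the fields therefore converge in joint moments to
$$(\text{root factor of }T)\cdot{:}\prod_{\beta}G_\beta{:}\,,\tag{16}$$
where $\beta$ runs over the branches at the root of $T$, and $(G_\beta)$ is a centered Gaussian family independent of $\omega_i$. The covariances are:

- $\int\lambda qq'\,d\nu$ for two noise branches;
- $\int kk'\,d\nu\cdot\lim\mathbb E[X_{T,i}X_{T',i}]$ for two branches with first edges $k(J),k'(J)$ and subtrees $T,T'$;
- zero for one branch of each kind.

*Induction.* Write $X\approx X'$ when $N^{-1}\mathbb E\|X-X'\|^2\to0$. This relation is preserved by matrices of bounded norm. By the moment bounds it is also preserved by coordinatewise polynomials.

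Suppose $R^t-x$ is equivalent to a combination of one-branch fields with root factor $1$, of limiting variance $\Sigma_t^2$. By (16) and the Hermite expansion, $\hat x^{t+1}-x$ is equivalent to a combination of tree fields. In this combination a root with $l$ branches carries $\sigma^{l+1}$ times a polynomial in $s$. For $l=1$ this factor is centered, since $\mathbb Ef_t'(S+\Sigma_tZ)=0$. So each of these trees $T$ may be attached to a new root by an edge $K_{t+1}$.

The resulting tree field differs from $(K_{t+1}X_T)_i$ only by the labellings in which a site of $T$ has label $i$. In the second moment of this difference, that site lies in the root block and keeps its parent edge. So the second moment is $O(\mu)$.

Equation (15) now gives the induction hypothesis at $t+1$. The same argument starts the induction from $\hat x^0_j-x_j=\sigma_j(\mathbb ES-s_j)$. ∎

It remains to choose the polynomials. By (4), $\Sigma_t^{-2}$ can be made arbitrarily close to $\Gamma(V_t)$.

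With $\gamma=\Sigma_t^{-2}$, consider
$$f^*(r)=V(\gamma)\Big(\frac{\mathbb E[S\mid S+\Sigma_tZ=r]}{\mathrm{mmse}(\gamma)}-\gamma r\Big).$$
By (11), $\mathbb E[Zf^*(S+\Sigma_tZ)]=0$ and $\mathbb E(f^*(S+\Sigma_tZ)-S)^2=V(\gamma)$. The exponential moment makes polynomials dense in $L^2$ of the law of $S+\Sigma_tZ$. Approximate $f^*$ by a polynomial, and subtract a small multiple of $r$ to restore the constraint $\mathbb E[Zf_t]=\Sigma_t\mathbb Ef_t'=0$. Then $V_{t+1}$ is arbitrarily close to $V(\gamma)$.

By continuity, for each fixed $t$ we can make $\Sigma_t^{-2}$ arbitrarily close to $\gamma_{t+1}$. As the estimate of $s_j$, apply a polynomial approximation of the scalar posterior mean to $\sigma_jR^t_j$. By Lemma III.3 its limiting error is arbitrarily close to $\mathrm{mmse}(\gamma_{t+1})$, which decreases to $E^{(\infty)}$. Together with Theorem I.3 and Remark I.2, this proves Theorem I.4. ∎

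## References

[1] J. Barbier, M. Dia, N. Macris and F. Krzakala, "The mutual information in random linear estimation," arXiv:1607.02335, 2016.

[2] G. Reeves and H. D. Pfister, "The replica-symmetric prediction for compressed sensing with Gaussian matrices is exact," arXiv:1607.02524, 2016.

[3] J. Barbier, F. Krzakala, N. Macris, L. Miolane and L. Zdeborová, "Optimal errors and phase transitions in high-dimensional generalized linear models," *Proc. Natl. Acad. Sci.*, 2019.

[4] D. L. Donoho, A. Maleki and A. Montanari, "Message-passing algorithms for compressed sensing," *Proc. Natl. Acad. Sci.*, 2009.

[5] M. Bayati and A. Montanari, "The dynamics of message passing on dense graphs, with applications to compressed sensing," *IEEE Trans. Inf. Theory*, 2011.

[6] F. Krzakala, M. Mézard, F. Sausset, Y. Sun and L. Zdeborová, "Statistical-physics-based reconstruction in compressed sensing," *Phys. Rev. X*, 2012.

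[7] D. L. Donoho, A. Javanmard and A. Montanari, "Information-theoretically optimal compressed sensing via spatial coupling and approximate message passing," *IEEE Trans. Inf. Theory*, 2013.

[8] J. Ma and L. Ping, "Orthogonal AMP," *IEEE Access*, 2017.

[9] S. Rangan, P. Schniter and A. K. Fletcher, "Vector approximate message passing," *IEEE Trans. Inf. Theory*, 2019.

[10] K. Takeuchi, "Rigorous dynamics of expectation-propagation-based signal recovery from unitarily invariant measurements," *IEEE Trans. Inf. Theory*, 2020.

[11] A. Abbara, A. Baker, F. Krzakala and L. Zdeborová, "On the universality of noiseless linear estimation with respect to the measurement matrix," arXiv:1906.04735, 2019.

[12] R. Dudeja, Y. M. Lu and S. Sen, "Universality of approximate message passing with semirandom matrices," *Ann. Probab.*, 2023.

[13] R. Dudeja, S. Sen and Y. M. Lu, "Spectral universality in regularized linear regression with nearly deterministic sensing matrices," *IEEE Trans. Inf. Theory*, 2024.

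[14] T. Wang, X. Zhong and Z. Fan, "Universality of approximate message passing algorithms and tensor networks," *Ann. Appl. Probab.*, 2024.

[15] M. Celentano, A. Montanari and Y. Wu, "The estimation error of general first order methods," arXiv:2002.12903, 2020.

[16] A. Montanari and Y. Wu, "Statistically optimal first order algorithms: a proof via orthogonalization," arXiv:2201.05101, 2022.

[17] T. Schramm and A. S. Wein, "Computational barriers to estimation from low-degree polynomials," *Ann. Statist.*, 2022.

[18] A. Montanari and A. S. Wein, "Equivalence of approximate message passing and low-degree polynomials in rank-one matrix estimation," arXiv:2212.06996, 2022.

[19] Y. Sohn and A. S. Wein, "Sharp phase transitions in estimation with low-degree polynomials," *Proc. STOC*, 2025.

[20] Z. Li, "Almost sharp equivalence between approximate message passing and low-degree polynomials," arXiv:2609.06988, 2026.

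[21] D. Fu, C. Jones, Y. Sohn and A. S. Wein, "Degree-$o(n)$ optimality of approximate message passing," arXiv:2611.35830, 2026.

[22] A. Damian, L. Pillaud-Vivien, J. D. Lee and J. Bruna, "Computational-statistical gaps in Gaussian single-index models," arXiv:2403.05529, 2024.

[23] C. Jones and L. Pesenti, "Fourier analysis of iterative algorithms," *Proc. ICALP*, 2025.

[24] A. Carpentier, S. M. Giancola, C. Giraud and N. Verzelen, "Low-degree lower bounds via almost orthonormal bases," arXiv:2509.09353, 2025.

[25] J. A. Mingo and R. Speicher, "Sharp bounds for sums associated to graphs of matrices," *J. Funct. Anal.*, 2012.

[26] A. Kotzig, "Eulerian lines in finite 4-valent graphs and their transformations," in *Theory of Graphs (Tihany, 1966)*, 1968.

[27] D. J. Kleitman and D. B. West, "Spanning trees with many leaves," *SIAM J. Discrete Math.*, 1991.

[28] D. Guo, Y. Wu, S. Shamai and S. Verdú, "Estimation in Gaussian noise: properties of the minimum mean-square error," *IEEE Trans. Inf. Theory*, 2011.

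[29] S. Janson, *Gaussian Hilbert Spaces*, Cambridge University Press, 1997.
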